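# Nearly Maximal Noise Sensitivity of Bounded-Depth Monotone Threshold Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benjamini, Kalai and Schramm conjectured that a monotone threshold circuit of bounded depth and size $M$ is stable under noise whose rate is inverse polylogarithmic in $M$. We show that no such statement holds, whatever the power of the logarithm. We construct monotone circuits of depth three and quasipolynomial size on $n$ bits whose output is decorrelated by noise of rate $n^{-1/2}(\log n)^{O(1)}$. Up to the logarithmic factor, no monotone function is more sensitive. At depth $D$, the size can be reduced to $\exp((\log n)^{1+O(1/D)})$.

*MSC2020:* 68Q06, 60C05, 94D10.

*Keywords:* depth reduction, Fourier spectrum, monotone threshold circuit, noise sensitivity.

## 1. Introduction

Let $x$ be uniformly distributed on $\{0,1\}^n$, and let $x^\varepsilon$ be obtained from $x$ by flipping each bit independently with probability $\varepsilon$. We study the noise sensitivity
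$$
\mathrm{NS}_\varepsilon(f)=\mathrm P\big(f(x)\neq f(x^\varepsilon)\big)
$$
of functions $f\colon\{0,1\}^n\to\{0,1\}$ computed by small circuits. An upper bound on this quantity places most of the Fourier spectrum of $f$ on low degrees. Such bounds are a main source of average-case circuit lower bounds and of learning algorithms [9, 10].

Two basic classes are known to be stable. First, if $f$ is computed by an AND/OR circuit of depth $D$ and size $M$, then Boppana's refinement [4] of the work of Linial, Mansour and Nisan [10] gives
$$
\mathrm{NS}_\varepsilon(f)\le \varepsilon\,(C\log M)^{D-1}. \tag{1}
$$
Second, a single threshold gate is stable regardless of its fan-in [3], and Peres [15] proved the bound $\mathrm{NS}_\varepsilon(f)\le C\sqrt\varepsilon$.

General threshold circuits compute parity at depth two, so they obey no bound of this kind. In 1999, Benjamini, Kalai and Schramm [3, Conjecture 7.3] proposed that the two results do have a common extension to *monotone* threshold circuits, in which all weights are nonnegative. Kalai returned to the conjecture in his 2018 ICM paper [7, Conjecture 9(i)]. In terms of noise stability, it predicts that at a fixed depth $D$,
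$$
\mathrm{NS}_\varepsilon(f)\to0\quad\text{whenever}\quad \varepsilon\,(\log M)^{K}\to0. \tag{2}
$$
The exponent proposed in [3] is $K=D-1$, as in (1). The substance of the conjecture, however, is that some finite $K=K(D)$ works. Any such exponent would give a quasipolynomial learning algorithm for monotone $\mathsf{TC}^0$ under the uniform distribution.

The available evidence is consistent with (2). Kane [8] proved that an intersection of $M$ halfspaces satisfies $\mathrm{NS}_\varepsilon(f)\le C\sqrt{\varepsilon\log M}$, and Qin, Yao, Zhao and Zhou [16] recently treated $k$-out-of-$M$ thresholds of halfspaces. Yao [19] and Håstad and Goldmann [5] proved strong worst-case lower bounds for monotone threshold circuits. Very sensitive monotone functions do exist: the main examples are recursive majorities and Talagrand's random formula [17], both analyzed by Mossel and O'Donnell [11]. But the known bounded-depth circuits for these functions have size $\exp(n^{\Omega(1)})$, so their critical noise rate is still a power of $1/\log M$.

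We show that (2) fails for every $K$, and by a wide margin. There are monotone circuits of depth three and size $\exp((\log n)^{C})$ such that
$$
\mathrm{NS}_\varepsilon(f)\to\frac12\quad\text{for}\quad\varepsilon=\frac{(\log n)^C}{\sqrt n}. \tag{3}
$$
Every monotone function is stable when $\varepsilon=o(n^{-1/2})$. Thus these circuits are essentially as sensitive as arbitrary monotone functions. In terms of the size, we obtain circuits of depth $D$ with
$$
\mathrm{NS}_\varepsilon(f)\to\frac12\quad\text{for}\quad\varepsilon=\exp\Big(-\tfrac14(\log M)^{D/(D+C)}\Big). \tag{4}
$$
The exponent of $\log M$ in (4) tends to one as $D$ grows, and it cannot exceed one.

The proof rests on an iterative randomized construction of a monotone real function with two properties. It always stays within a bounded distance of the average of its arguments, yet near a typical point it depends on a single argument. The second property produces sensitivity. The first allows most subformulas to be replaced by plain averages when we verify a lower bound on the function, and a lower bound on an average is checked by one threshold gate. With a suitable sequence of scales, the verification takes a polylogarithmic number of steps on average. A standard depth reduction then turns it into a circuit.

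Section 2 states the results. Section 3 develops the construction and the depth reduction. Section 4 combines them to prove the results of Section 2.

### 1.1. Notation

For $y\in\mathbb R^d$, we write $\bar y=d^{-1}\sum_jy_j$ and $\|y\|=\max_j|y_j|$. For a scalar $t$, the vector $y+t$ has coordinates $y_j+t$. Logarithms are natural unless a base is shown. The letters $C,C_0,C_1$ denote universal positive constants, and the value of $C$ may change between appearances.

## 2. Main Results

We first fix the circuit model and then state the results.

### 2.1. Circuits and Noise

A *monotone threshold gate* maps $z\in\{0,1\}^k$ to $1\{\sum_iw_iz_i\ge t\}$, where all $w_i\ge0$. A *counting gate* is the special case in which all weights equal one. In particular, AND, OR and the two constants are counting gates. A *monotone threshold circuit* consists of monotone threshold gates applied to unnegated variables. Its depth is the number of layers of gates. We measure size by the number of wires, so our upper bounds also apply to the number of gates.

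We will use the standard identities [14]
$$
\mathrm{Cov}\big(f(x),f(x^\varepsilon)\big)=\sum_{S\ne\emptyset}(1-2\varepsilon)^{|S|}\hat f(S)^2=\mathrm{Var}(f)-\tfrac12\mathrm{NS}_\varepsilon(f), \tag{5}
$$
where $\hat f(S)$ are the Fourier–Walsh coefficients. For $\varepsilon\in[0,1/2]$, they show that the covariance is nonnegative, and that $\mathrm{NS}_\varepsilon(f)$ is nondecreasing in $\varepsilon$ and at most $1/2$.

### 2.2. Main Results

**Theorem 2.1 (Nearly Maximal Noise Sensitivity).** *There is a universal constant $C$ such that the following holds for every $D\ge3$ and all $n\ge n_0(D)$. Some function $f\colon\{0,1\}^n\to\{0,1\}$ is computed by a monotone threshold circuit of depth at most $D$ and size at most*
$$
\exp\big((\log n)^{1+C/D}\big)
$$
*and satisfies*
$$
\Big|\mathrm E f-\frac12\Big|\le\frac C{\log n},\qquad 
\mathrm{NS}_\varepsilon(f)\ge\frac12-\frac C{\log n}\quad\text{for all}\quad\frac{(\log n)^C}{\sqrt n}\le\varepsilon\le\frac12 .
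$$
*The bottom layer consists of counting gates, and all other gates are AND or OR gates. For $D=3$, the circuit is an OR of ANDs of counting gates.*

At depth three, each input of the top gate is an intersection of halfspaces, and so is stable at rate $o(1/\log M)$ by [8]. A single further OR gate therefore destroys stability almost completely.

The first corollary expresses the theorem in terms of the size and disproves (2).

**Corollary 2.1 (Failure of Polylogarithmic Stability).** *There is a universal constant $C$ such that the following holds for every $D\ge3$. For all large $M$, there is a function $f_M$, computed by a monotone threshold circuit of depth at most $D$ and size at most $M$, such that $\mathrm{NS}_{1/T}(f_M)\to1/2$ as $M\to\infty$, where*
$$
T=\exp\Big(\tfrac14(\log M)^{D/(D+C)}\Big). \tag{6}
$$

The formulation in [3] measures the typical degree of $f$ through the quantity $J(f)=\sum_{S\neq\emptyset}\hat f(S)^2/|S|$. One might hope that at least an inverse polylogarithmic fraction of the spectrum lies on polylogarithmic degrees. The second corollary rules this out as well.

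**Corollary 2.2 (Absence of Low-Degree Fourier Weight).** *There is a universal constant $C$ such that the following holds for every $D\ge3$, with $T$ as in (6). For all large $M$, there is a function $g$, computed by a monotone threshold circuit of depth at most $D$ and size at most $M$, such that*
$$
\mathrm{Var}(g)\ge\frac15\quad\text{and}\quad\sum_{1\le|S|\le T}\hat g(S)^2\le\frac1T .
$$
*In particular, $J(g)\le2/T$.*

**Remark 2.1 (On Sharpness).** A monotone function of $n$ bits has total influence at most $\sqrt n$, so $\mathrm{NS}_\varepsilon(f)\le\varepsilon\sqrt n$; see [14]. Hence the noise rate in Theorem 2.1 is optimal up to the logarithmic factor. A circuit of size $M$ depends on at most $M$ variables, so the exponent $D/(D+C)$ in (6) cannot be replaced by a number greater than one. We have not optimized $C$. We do not know whether sensitivity at rate $M^{-\Omega(1)}$ is possible at a fixed depth.

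## 3. Main Theoretical Arguments

Both parts of this section use the following notion. A *statement* is a $\{0,1\}$-valued function on a set $\Omega$, and certain statements are designated as *tests*. A *$b$-derivation* of a statement $\varphi$ at a point $\omega\in\Omega$ is a rooted tree labelled by statements such that:

- the root has label $\varphi$, and every vertex has at most $b$ children;
- the label of each internal vertex is implied, everywhere on $\Omega$, by the conjunction of the labels of its children;
- the label of each leaf is a test that holds at $\omega$.

The size of a derivation is its number of edges.

### 3.1. Iterative Randomized Staircases

Let $H$ be a large integer, $N=2^H$ and $\Omega=[0,N]^N$. In this subsection, the tests are the statements $1\{\bar y_B\ge t\}$, where $t\in\mathbb R$ and $\bar y_B$ is the average of $y$ over a dyadic block $B\subset\{1,\dots,N\}$.

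**Theorem 3.1 (An Approximate Average That Follows One Coordinate).** *There are universal constants $\sigma_0\in(0,1]$ and $C_1$ such that the following holds for all large $H$. There exist an integer $2\le b\le C_1\log^5H$, a random nondecreasing function $U\colon\mathbb R^N\to\mathbb R$, and nonnegative random variables $X(y)$, $y\in\Omega$, with these properties.*

*(i) For every realization and every $y$, we have $|U(y)-\bar y|\le1$.*

*(ii) For every $y$, with probability at least $1/2$ there is an index $j$ such that*
$$
U(z)-U(y)=z_j-y_j\quad\text{whenever }\|z-y\|\le\sigma_0 .
$$

*(iii) For every realization and every $t\in\mathbb R$, there is a family $\mathcal F$ of at most $\exp(2H\log H)$ statements with the following property. At each $y\in\Omega$ with $U(y)\ge t$, the statement $1\{U\ge t\}$ has a $b$-derivation of size at most $X(y)$ whose internal labels lie in $\mathcal F$.*

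*(iv) For every $y\in\Omega$, we have $\mathrm E[X(y)]\le H^{C_1}$.*

We construct $U$ in $H$ steps, each of which doubles the number of arguments. Lemmas 3.1–3.4 analyze one step, and Lemma 3.5 supplies the scales at which the steps are applied.

Every random function below is determined by finitely many independent uniform variables. We identify the function with these variables, so that a copy of the function includes a copy of its entire construction. Each function $V$ that we construct will satisfy the following two conditions, the second for a suitable $\alpha$.

**Condition T:** *Every realization of $V$ is nondecreasing and satisfies $V(y+t)=V(y)+t$ for all $y$ and all scalars $t$.*

**Condition A($\alpha$):** *For every $y$, we have $|V(y)-\bar y|\le\alpha$ for every realization, and $V(y)-\bar y$ has a symmetric distribution.*

Condition T implies that $|V(z)-V(y)|\le\|z-y\|$.

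We now describe one step. Fix an integer $R\ge1$ and disjoint index sets $I_1,\dots,I_R$ with $|I_r|=10^5\cdot32^r+1$. Put
$$
a_r=4^{-r},\qquad J_r=I_1\cup\dots\cup I_r,\qquad b=2|J_R|+1 .
$$
Let $\psi(u)=20-\mathrm{dist}(u,80\mathbb Z)$. This is a triangular wave with slopes $\pm1$ and range $[-20,20]$.

Let $\alpha>0$, and let $V$ be a random function on $\mathbb R^d$ satisfying Conditions T and A($4\alpha$). For $i\in J_R$, take copies $V_{i1},V_{i2}$ of $V$ and a phase $\theta_i$ uniform on $[0,80)$, all independent. For $y=(y^1,y^2)\in\mathbb R^{d}\times\mathbb R^d$, write $V_{ih}(y)$ for $V_{ih}(y^h)$. Define the *staircases*
$$
\begin{aligned}
W_i&=\frac{V_{i1}+V_{i2}}2+\alpha\,\psi\Big(\frac{V_{i1}-V_{i2}}{2\alpha}+\theta_i\Big)\\
&=\max_{k\in\mathbb Z}\ \min\big\{V_{i1}+\alpha(20+\theta_i-80k),\ V_{i2}+\alpha(20-\theta_i+80k)\big\}.
\end{aligned}\tag{7}
$$
The second line follows from $\psi(u)=\max_k(20-|u-80k|)$. Let $m_r$ be the median of $(W_i)_{i\in I_r}$. Set $G_{R+1}(y)=\bar y$ and
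$$
G_r=\max\big\{G_{r+1}-\alpha a_r,\ \min\{m_r,\ G_{r+1}+\alpha a_r\}\big\},\qquad r=R,\dots,1 . \tag{8}
$$
The output of the step at scale $\alpha$ is $U=G_1$.

The three operations have different roles. A staircase locally follows one of its two inputs. The medians bring the value closer to $\bar y$ with high probability. The truncations (8) make this closeness certain, while the output only rarely follows $\bar y$ itself.

All these functions satisfy Condition T. Since $\sum_{q>r}a_q=a_r/3$, we also have
$$
|G_{r+1}(y)-\bar y|\le\alpha a_r/3\quad\text{and}\quad|U(y)-\bar y|\le\alpha/3\qquad\text{for all }y. \tag{9}
$$

In Lemmas 3.1–3.4, the point $y\in\mathbb R^{2d}$ is fixed. Put $w_i=(W_i(y)-\bar y)/\alpha$ and $w=(w_i)_{i\in J_R}$. Let $\psi_i$ be the value of $\psi$ in (7) at $y$, and let $k_i$ attain the maximum in (7). Let $s_i\in\{1,2\}$ indicate the smaller of the two terms for $k=k_i$. Ties have probability zero and are broken by a fixed rule. The two terms are equal to
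$$
W_i(y)\quad\text{and}\quad W_i(y)+2\alpha(20-\psi_i). \tag{10}
$$
The construction commutes with rescaling, so we take $\alpha=1$ in the proofs of these four lemmas.

The first lemma shows that selecting a staircase according to its value does not bias its inputs.

**Lemma 3.1 (Decoupling).** *The variables $w_i$ are independent and symmetric. Their density is at most $1/40$ everywhere and equals $1/40$ on $[-16,16]$. On the event $|w_i|\le16$, the conditional law of $(V_{i1},V_{i2})$ given $(w_j,s_j)_{j\in J_R}$ is its unconditional law. Moreover, $U$ satisfies Condition A($\alpha$).*

*Proof.* We have $w_i=e_i+\psi_i$, where
$$
e_i=\tfrac12\big(V_{i1}(y)+V_{i2}(y)\big)-\bar y
$$
is symmetric and $|e_i|\le4$. Given $(V_{i1},V_{i2})$, the argument of $\psi$ is uniform modulo $80$. Hence $\psi_i$ is uniform on $[-20,20]$, and the sign of the slope of $\psi$, which determines $s_i$, is an independent fair coin.

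The conditional density of $(w_i,s_i)$ is therefore $1/80$ on $[e_i-20,e_i+20]\times\{1,2\}$. On $[-16,16]\times\{1,2\}$, this density does not depend on $(V_{i1},V_{i2})$. Together with independence over $i$, this proves all assertions but the last. The last follows from (9), because $U(y)-\bar y$ is an odd function of $w$. ∎

Call $r\in\{1,\dots,R\}$ *good* if $|m_r(y)-\bar y|\le\alpha a_r/3$. Let $\kappa$ be the first good index, with $\kappa=R+1$ if there is none, and let $K=\min\{\kappa,R\}$. Put $\Lambda_r=a_r\mathbb Z\cap[-1,1]$. Let $\Pi(\sigma)$ be the number of ordered pairs $i\ne j$ in $J_K$ such that $\mathrm{dist}(w_i-w_j,\Lambda_K)\le\sigma$.

**Lemma 3.2 (Near Ties).** *For every $\sigma>0$,*
$$
\mathrm P(\kappa=R+1)\le\exp(-2^{R+1}),\qquad\mathrm E[4^K]\le C,\qquad\mathrm E[\Pi(\sigma)]\le C\sigma,
$$
*where $C$ does not depend on $R$.*

*Proof.* Fix $i\ne j$ and $r\le R$. Choose $\ell=|I_r|-2$ elements of $I_r\setminus\{i,j\}$. If $m_r(y)-\bar y>a_r/3$, then at least $(\ell-1)/2$ of the corresponding coordinates of $w$ exceed $a_r/3$. By Lemma 3.1, each does so with probability $1/2-a_r/120$. Their number thus exceeds its mean by at least $\ell a_r/120-1/2\ge\ell a_r/240$. Hoeffding's inequality [6] and symmetry give
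$$
\mathrm P(r\text{ is not good}\mid w_i,w_j)\le2\exp\big(-\ell a_r^2/28800\big)\le2\exp(-3\cdot2^r)\le\exp(-2^{r+1}).
$$
Consequently, $\mathrm P(\kappa\ge r\mid w_i,w_j)\le p_r$ for $1\le r\le R+1$, where $p_1=1$ and $p_r=\exp(-2^r)$ for $r\ge2$. This gives the first two bounds. Since $w_i-w_j$ has density at most $1/40$,
$$
\mathrm E[\Pi(\sigma)]\le\sum_{r=1}^R|J_r|^2\,p_r\,|\Lambda_r|\,\frac{2\sigma}{40}\le C\sigma\sum_{r\ge1}4096^rp_r\le C\sigma .\qquad∎
$$

**Lemma 3.3 (Following One Input).** *Let $\sigma>0$. There are an event $\mathcal E$ and an index $i$, both determined by $w$, such that*
$$
\mathrm P(\mathcal E^c)\le C_0\sigma/\alpha+\exp(-2^{R+1}),
$$
*and on $\mathcal E$ we have $|w_i|\le1$ and*
$$
U(z)-U(y)=V_{is_i}(z)-V_{is_i}(y)\quad\text{whenever }\|z-y\|\le\sigma .
$$

*Proof.* Let $\mathcal E=\{\kappa\le R,\ 6\sigma\le a_K,\ \Pi(2\sigma)=0\}$. The probability bound follows from Lemma 3.2 and Markov's inequality.

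Suppose that $\mathcal E$ holds, and let $z$ range over the ball $\|z-y\|\le\sigma$. Then
$$
|m_\kappa(z)-\bar z|\le a_\kappa/3+2\sigma\le2a_\kappa/3,
$$
so $G_\kappa=m_\kappa$ on the ball, by (8) and (9). On the ball, $U$ is therefore obtained by a fixed sequence of maxima and minima from the functions
$$
W_i+o,\qquad i\in J_\kappa,\quad o\in a_\kappa\mathbb Z\cap[-1/3,1/3].
$$
The order of these functions is constant on the ball. Indeed, two of them with the same $i$ differ by a constant, and two with different indices differ at $y$ by more than $2\sigma$. Hence $U=W_i+o$ throughout the ball, for one pair $(i,o)$ determined by $w$.

By (9), we have $|w_i|\le2/3$, and so $|\psi_i|\le5$. The argument of $\psi$ in (7) is thus at distance at least $15$ from the corners of $\psi$, and it moves by at most $\sigma<1$ on the ball. It follows that $W_i-V_{is_i}$ is constant there. ∎

The next lemma reduces a lower bound on $U$ to lower bounds on its inputs. The important feature of (12) is that its leading term is exactly one.

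**Lemma 3.4 (Touching Minorant).** *There are a set $Q\subset J_R$ and numbers $c_0$ and $c_{ih}$, for $i\in Q$ and $h=1,2$, depending on $y$ and on the realization, such that*
$$
U(z)\ge\min\Big\{\bar z+c_0,\ \min_{i\in Q,\,h=1,2}\big(V_{ih}(z)+c_{ih}\big)\Big\}\quad\text{for all }z, \tag{11}
$$
*with equality at $z=y$. They satisfy $c_{i1}\in\alpha(\theta_i+4^{-R}\mathbb Z)$ and $c_{i2}\in\alpha(-\theta_i+4^{-R}\mathbb Z)$.*

*Define the gaps $g_{ih}=V_{ih}(y)+c_{ih}-U(y)\ge0$. Then, for $0<\sigma\le8\alpha$ and any nonnegative measurable functionals $\Phi_1,\Phi_2$ of $V$,*
$$
\mathrm E\Big[\sum_{i\in Q}\sum_{h=1}^21\{g_{ih}\le\sigma\}\,\Phi_h(V_{ih})\Big]\le\Big(1+\frac{C_0\sigma}\alpha\Big)\max_{h=1,2}\mathrm E[\Phi_h(V)] . \tag{12}
$$

*Proof.* For each $r<\kappa$, both inequalities
$$
G_r\ge G_{r+1}-a_r\qquad\text{and}\qquad G_r\ge\min\{m_r,\ G_{r+1}+a_r\}
$$
hold everywhere. Choose the first of them that is an equality at $y$. If $\kappa\le R$, use in addition
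$$
G_\kappa(z)\ge\min\{m_\kappa(z),\ \bar z+2a_\kappa/3\}.
$$
This follows from (8) and (9), and it is an equality at $y$ because $\kappa$ is good. If $\kappa=R+1$, use $G_\kappa(z)=\bar z$ instead.

For each median that appears, use
$$
m_r\ge\min\{W_i\colon i\in I_r,\ W_i(y)\ge m_r(y)\}.
$$
This holds everywhere because the minimum is over more than half of $I_r$, and it is an equality at $y$. Combining these inequalities gives
$$
U(z)\ge\min\Big\{\bar z+c_0,\ \min_{i\in Q}\big(W_i(z)+o_i\big)\Big\},
$$
with equality at $y$. Here $Q\subset J_K$ and $o_i\in a_K\mathbb Z\cap[-1/3,1/3]$ are determined by $w$. Finally, bound each $W_i$ from below by the term $k=k_i$ in (7). This proves (11), with $c_{ih}$ of the stated form.

To prove (12), put $g_i=w_i+o_i-(U(y)-\bar y)\ge0$ for $i\in Q$. This is a function of $w$. By (10), the gap $g_{is_i}$ equals $g_i$, and the other gap equals $g_i+2(20-\psi_i)$. If $g_i\le8$, then $|w_i|\le9$ and $\psi_i\le13$, so the other gap is at least $14$.

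Only the terms with $h=s_i$ and $g_i\le\sigma$ therefore contribute to (12), and Lemma 3.1 applies to each of them. Conditioning on $(w_j,s_j)_{j\in J_R}$, we bound the left-hand side of (12) by
$$
\mathrm E\big[\#\{i\in Q\colon g_i\le\sigma\}\big]\cdot\max_h\mathrm E[\Phi_h(V)].
$$
If $i\ne j$ and $g_i,g_j\le\sigma$, then $w_i-w_j$ is within $\sigma$ of $o_j-o_i\in\Lambda_K$. Hence the cardinality above is at most $1+\Pi(\sigma)$, and Lemma 3.2 completes the proof. ∎

It remains to choose the scales. A branch of a derivation will end as soon as it reaches a step whose scale is small compared with the margin by which its statement holds. Small scales should thus occur often enough to end branches. They should also be rare, since by (12) they create new branches.

**Lemma 3.5 (Choice of Scales).** *For every $H\ge1$, there are integers $\alpha_0,\dots,\alpha_{H-1}\in[1,H^2]$ such that $\alpha_0=1$, $\alpha_{l+1}\le4\alpha_l$ and $\sum_l1/\alpha_l\le2$. Moreover, with $\beta_{l,k}=\min_{l\le j\le k}\alpha_j$,*
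$$
\sum_{l=0}^k\frac{\beta_{l,k}}{\alpha_l}\le3\log_2H+1\qquad\text{for all }0\le k<H . \tag{13}
$$

*Proof.* Let $\omega_0$ be the one-letter word $0$. For $s\ge1$, let $\omega_s$ be the letter $s$ followed by two copies of $\omega_{s-1}$. The word $\omega_s=\nu_0\nu_1\cdots$ has length $2^{s+1}-1$, contains the letter $\nu$ exactly $2^{s-\nu}$ times, and satisfies $\nu_{l+1}\ge\nu_l-1$. In particular,
$$
\sum_l4^{\nu_l-s}\le2 . \tag{14}
$$

We claim that, for every position $k$ of $\omega_s$,
$$
\sum_{l\le k}4^{\nu_l-\max_{l\le j\le k}\nu_j}\le3s+1 .
$$
This is clear for $s=0$. For $s\ge1$, the first letter contributes $1$. The copy of $\omega_{s-1}$ containing $k$, if any, contributes at most $3s-2$ by induction. If $k$ lies in the second copy, then the maximum is at least $s-1$ for every $l$ in the first copy, and so the first copy contributes at most $2$ by (14). This proves the claim.

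Take $s=\lfloor\log_2H\rfloor$ and $\alpha_l=4^{s-\nu_l}$ for $0\le l<H$. ∎

*Proof of Theorem 3.1.* Take $R=\lceil\log_2\log(4H)\rceil$. Then $\exp(-2^{R+1})\le1/(4H)$, and $b\le C\log^5H\le H$ for large $H$.

Let $U_H$ be the identity on $\mathbb R$. For $l=H-1,\dots,0$, obtain $U_l$ from $U_{l+1}$ by one step at scale $\alpha_l$. By Lemma 3.1 and the inequality $\alpha_{l+1}\le4\alpha_l$, each step is legitimate, and $U_l$ satisfies Conditions T and A($\alpha_l$). Set $U=U_0$. Property (i) holds because $\alpha_0=1$. We verify the other properties in three steps.

**Step 1.** We first prove (ii). Let $\pi_l$ be the supremum over $y$ of the probability that the conclusion of (ii) fails for $U_l$ at $y$. Then $\pi_H=0$. On the event $\mathcal E$ of Lemma 3.3, the function $U_l$ follows one of its inputs. By Lemma 3.1, this input is conditionally a copy of $U_{l+1}$. Hence
$$
\pi_l\le\frac{C_0\sigma_0}{\alpha_l}+\frac1{4H}+\pi_{l+1}.
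$$
Summing over $l$ gives $\pi_0\le2C_0\sigma_0+1/4\le1/2$ for a small universal $\sigma_0$.

**Step 2.** We next construct the derivations. The construction of $U$ is a tree. A node $v$ at level $l$ carries a copy $U_v$ of $U_l$, which acts on a dyadic block with average $\bar y_v$. Let $[v,\tau]$ denote the statement $1\{U_v\ge\tau\}$. If it holds at $y$, call $U_v(y)-\tau\ge0$ its *slack*.

Starting from $[\mathrm{root},t]$, we derive each statement $[v,\tau]$ at level $l$ as follows.

- If $l=H$, the statement is itself a test.
- If $l<H$ and the slack exceeds $2\alpha_l$, we derive it from the single test $1\{\bar y_v\ge\tau+\alpha_l\}$. By Condition A($\alpha_l$), this test holds at $y$ and implies $[v,\tau]$ everywhere.
- Otherwise we *expand* it. Using (11), we derive it from the test $1\{\bar y_v\ge\tau-c_0\}$ and the statements $1\{V_{ih}\ge\tau-c_{ih}\}$, for $i\in Q$ and $h=1,2$.

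An expansion has at most $b$ premises, and all of them hold at $y$. The slack of the premise concerning $V_{ih}$ is the slack of $[v,\tau]$ plus $g_{ih}$.

The scales are integers. By Lemma 3.4, the thresholds that can occur at a node $v$ therefore lie in a single coset of $4^{-R}\mathbb Z$. This coset depends on $t$ and on the phases above $v$, but not on $y$. On $\Omega$, the function $U_v$ takes values in $[-H^2,N+H^2]$. Thus, for large $H$, the coset gives at most $N^2$ distinct statements at $v$. There are at most $b^H$ nodes at levels less than $H$, so all internal labels lie in a family of size at most $b^HN^2\le\exp(2H\log H)$.

**Step 3.** Finally, we bound the size of the derivations. Fix $y$ and $0\le k<H$. Suppose that a statement at level $k$ is expanded. Then all its ancestors are expanded too, so the slack at level $j$ on the path leading to it is at most $2\alpha_j$. Slacks do not decrease along the path. Hence the gap used in passing from level $l$ to level $l+1$ is at most $2\beta_{l+1,k}$.

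For a node $v$ at level $l\le k$, let $X_{v,k}$ count the paths from $v$ to level $k$ with the following property: each passage from a level $j$ to level $j+1$ goes to an input that appears in (11) with gap at most $2\beta_{j+1,k}$. This number depends only on $y$ and on the construction of $U_v$. Let $\chi_l$ be the supremum over $y$ of its expectation, so that $\chi_k=1$.

For $l<k$, we have $\beta_{l+1,k}\le\alpha_{l+1}\le4\alpha_l$. It follows that (12) applies with $\sigma=2\beta_{l+1,k}$, and also that $\beta_{l+1,k}\le4\beta_{l,k}$. Therefore
$$
\chi_l\le\Big(1+\frac{8C_0\beta_{l,k}}{\alpha_l}\Big)\chi_{l+1}.
$$
By (13),
$$
\chi_0\le\exp\big(8C_0(3\log_2H+1)\big)\le H^C .
$$

The derivation has at most $X_{\mathrm{root},k}$ expanded statements at level $k$. Each has at most $b$ premises, and a premise that is not expanded adds at most one further edge. For every $t$, the size of the derivation is thus at most
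$$
X(y)=2b\sum_{k=0}^{H-1}X_{\mathrm{root},k}.
$$
This also covers the case in which the root is not expanded, since $X_{\mathrm{root},0}=1$. Together with Step 2, this proves (iii), and the bound on $\chi_0$ proves (iv). ∎

### 3.2. Short Derivations and Depth Reduction

We now take $\Omega=\{0,1\}^n$ and let the tests be counting gates applied to sets of variables. The next theorem uses the classical idea of guessing a few intermediate states and verifying the resulting pieces in parallel. This idea goes back to Nepomnjaščiĭ [12]; see [2] for a version for Boolean circuits and [1, 18] for related reductions based on proof trees. We include a proof because we need the circuit to be monotone.

**Theorem 3.2 (Monotone Depth Reduction).** *Let $\mathcal S$ be a family of at least two statements, let $\varphi\in\mathcal S$, and let $b,L,\Delta$ be positive integers. Put*
$$
q=\max\{b,\lceil L^{1/\Delta}\rceil\}\quad\text{and}\quad m=2bq+1 .
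$$
*There is a function $f\le\varphi$ such that $f(x)=1$ whenever $\varphi$ has a $b$-derivation at $x$ of size at most $L$ with all labels in $\mathcal S$. It is computed by a circuit of size at most $(n+2\Delta)(m|\mathcal S|^m)^\Delta$, consisting of $2\Delta$ alternating layers of OR and AND gates, with OR at the top, above one layer of counting gates.*

*Proof.* For $\xi\in\mathcal S$ and $Y\subset\mathcal S$, we define formulas $F_j(\xi,Y)$. Let $F_0(\xi,Y)=1$ if the conjunction of the statements in $Y$ implies $\xi$. If it does not, let $F_0(\xi,Y)=\xi$ when $\xi$ is a test, and $F_0(\xi,Y)=0$ otherwise. Set
$$
F_{j+1}(\xi,Y)=\bigvee_{(\xi_1,\dots,\xi_k)}\ \bigwedge_{i=1}^kF_j\big(\xi_i,\ Y\cup\{\xi_1,\dots,\xi_{i-1}\}\big),
$$
where the disjunction is over sequences in $\mathcal S$ with $k\le m$ and $\xi_k=\xi$. There are at most $|\mathcal S|^m$ such sequences. Hence $f=F_\Delta(\varphi,\emptyset)$ has the stated form and size.

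Suppose that $F_j(\xi,Y)$ and all statements in $Y$ hold at $x$. Induction on $j$, and then along the sequence $\xi_1,\dots,\xi_k$, shows that $\xi$ holds at $x$. Thus $f\le\varphi$.

Call a tree a *$Y$-derivation* if it is a $b$-derivation with labels in $\mathcal S$, except that leaves may also have labels in $Y$. We claim that, for $j\ge1$, a $Y$-derivation of $\xi$ at $x$ of size at most $q^j$ makes $F_j(\xi,Y)$ true at $x$. For $j=1$, it suffices to list the at most $q+1\le m$ labels with children before parents.

Suppose that the claim holds for $j$, and consider a $Y$-derivation of size at most $q^{j+1}$. Put $e=\lfloor q^j/b\rfloor\ge1$. As long as the tree has at least $e$ edges, choose a lowest vertex whose subtree has at least $e$ edges. The subtree of each child has at most $e-1$ edges, so the chosen subtree has at most $be\le q^j$ edges. Record the label of the vertex and delete its descendants.

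This happens at most $q^{j+1}/e\le2bq$ times, after which we record $\xi$. Each recorded label has a derivation of size at most $q^j$ from true tests, from $Y$ and from the labels recorded earlier. The induction hypothesis now gives the claim for $j+1$. Since $q^\Delta\ge L$, the theorem follows. ∎

## 4. Proofs of Theorem 2.1 and Corollaries 2.1 and 2.2

We prove Theorem 2.1 by applying the function $U$ of Theorem 3.1 to block sums of bits. A random level set of $U$ then has sensitivity at least of order $1/H$ at noise rate $1/N$. We balance this function and raise its sensitivity to nearly $1/2$ with a small recursive majority, a standard amplification device [3, 13]. These operations keep derivations short, so Theorem 3.2 applies.

*Proof of Theorem 2.1.* Let $H$ be large and $N=2^H$. We proceed in four steps.

**Step 1.** We first construct a weakly sensitive function. Divide $N^2$ bits into $N$ blocks of $N$ bits. Put $\lambda=\sigma_0/H$, and let $y_j(x)$ be $\lambda$ times the number of ones in block $j$. Write $y=y(x)$, $y'=y(x^{1/N})$ and $\mu=\lambda N/2$.

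Both $\bar y$ and $\bar y'$ have mean $\mu$ and variance $\lambda^2/4$. By Chebyshev's inequality and Theorem 3.1(i), both $U(y)$ and $U(y')$ lie in $[\mu-2,\mu+2]$ with probability $1-o(1)$. The probability that some block receives more than $H$ flips is at most $N/(H+1)!=o(1)$. Thus $\|y'-y\|\le\sigma_0$ with probability $1-o(1)$.

With probability at least $1/2$, the index $j$ of Theorem 3.1(ii) exists at $y$. It is determined by $x$ and $U$. Given these, block $j$ receives exactly one flip with probability $(1-1/N)^{N-1}\ge1/e$. Therefore, with probability at least $1/(2e)-o(1)\ge1/6$,
$$
|U(y)-U(y')|=\lambda\quad\text{and}\quad U(y),U(y')\in[\mu-2,\mu+2].
$$

Let $t$ be an independent uniform variable on $[\mu-2,\mu+2]$, and put $g(x)=1\{U(y(x))\ge t\}$. Averaging over $U$ and $t$, we obtain
$$
\mathrm E[\mathrm{NS}_{1/N}(g)]\ge\frac\lambda{24}=2\gamma,\qquad\text{where }\gamma=\frac{\sigma_0}{48H}.
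$$
Let $\bar X$ be the average of $X(y(x))$ over $x$. By Theorem 3.1(iv), the expectation of $\mathrm{NS}_{1/N}(g)-\gamma H^{-C_1}\bar X$ is at least $\gamma$. We may thus fix a realization of $(U,t)$ for which
$$
\mathrm{NS}_{1/N}(g)\ge\gamma\quad\text{and}\quad\bar X\le H^{C_1}/\gamma . \tag{15}
$$

**Step 2.** We next balance $g$. Let $p=\mathrm Eg$, and suppose that $p\ge1/2$. All atoms of the Binomial$(N,1/2)$ distribution are at most $N^{-1/2}$. Hence there is a counting gate $h$ on $N$ new bits with
$$
\frac1{2p}\le\mathrm Eh\le\frac1{2p}+N^{-1/2}.
$$
Put $g'=g\wedge h$. By (5), the gate $h$ equals one both before and after the noise with probability at least $(\mathrm Eh)^2\ge1/4$. Consequently,
$$
|\mathrm Eg'-1/2|\le N^{-1/2}\quad\text{and}\quad\mathrm{NS}_{1/N}(g')\ge\gamma/4 . \tag{16}
$$
If $p<1/2$, we exchange the roles of zero and one and take $g'=g\vee h$, which again gives (16).

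**Step 3.** We now amplify the sensitivity. Put $\rho_0=1-2\,\mathrm{NS}_{1/N}(g')\in[0,1-\gamma/2]$. The pair $(g'(x),g'(x^{1/N}))$ is exchangeable. By (16), its law is within total variation distance $N^{-1/2}$ of the law of two uniform bits with correlation $\rho_0$.

Applying majority to three independent pairs of uniform bits with correlation $\rho\in[0,1)$ gives a pair of uniform bits with correlation $\rho'=(3\rho+\rho^3)/4$. Moreover,
$$
\frac{\rho'}{1-\rho'}=\frac\rho{1-\rho}\cdot\frac{3+\rho^2}{4+\rho+\rho^2}\le\frac34\cdot\frac\rho{1-\rho}.
$$
After $k=\lceil\log(2H/\gamma)/\log(4/3)\rceil\le C\log H$ rounds, the correlation is thus at most $1/H$.

Let $F$ be the ternary recursive majority of height $k$, applied to copies of $g'$ on disjoint variables. It has $n_H=3^k(N^2+N)$ variables. Since $3^kN^{-1/2}\le1/(2H)$ for large $H$,
$$
|\mathrm EF-1/2|\le1/H\quad\text{and}\quad\mathrm{NS}_{1/N}(F)\ge1/2-1/H . \tag{17}
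$$

**Step 4.** Finally, we construct the circuit. Composed with $x\mapsto y(x)$, the tests of Section 3.1 become counting gates, and at most $2N(N^2+2)$ of these are distinct. For each of the $3^k$ copies, put into $\mathcal S$ these gates, the statements of $\mathcal F$ composed with $y(x)$, and the functions $g$, $h$ and $g'$. Add the functions computed at the nodes of the majority tree. Then $|\mathcal S|\le\exp(3H\log H)$.

A true majority follows from two true inputs. A true copy of $g'$ follows from $g$ and $h$, or from one of them. Hence, if $F(x)=1$, then $F$ has a $b$-derivation at $x$ whose size is at most $4\cdot3^k$ plus the sum of the values of $X$ over the copies. By (15) and Markov's inequality, there is an integer $L\le H^C$ such that this bound exceeds $L$ with probability at most $1/H$.

Apply Theorem 3.2 with $\varphi=F$ and $\Delta=\lfloor(D-1)/2\rfloor\ge D/4$. The resulting function $f$ has a circuit of depth at most $D$, and $\mathrm P(f\ne F)\le1/H$. By (17),
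$$
|\mathrm Ef-1/2|\le2/H\quad\text{and}\quad\mathrm{NS}_{1/N}(f)\ge1/2-3/H .
$$
Since $m\le Cb^2L^{1/\Delta}$, the logarithm of the size of the circuit is at most
$$
C\Delta\,H^{1+C/\Delta}\log^{11}H . \tag{18}
$$

Given a large $n$, take the largest $H$ with $n_H\le n$ and leave the remaining variables unused. Then $N^2\le n<n_{H+1}\le N^2H^C$. It follows that
$$
\tfrac12\log n\le H\le\log n\quad\text{and}\quad\frac1N\le\frac{(\log n)^C}{\sqrt n}.
$$
For $n\ge n_0(D)$, the quantity (18) is at most $(\log n)^{1+C/D}$, after enlarging $C$. The monotonicity of $\mathrm{NS}_\varepsilon(f)$ in $\varepsilon$ completes the proof. ∎

*Proof of Corollary 2.1.* Apply Theorem 2.1 with $n=\lfloor\exp((\log M)^{D/(D+C)})\rfloor$. The size is at most $M$, and $1/T\ge n^{-1/3}\ge(\log n)^C/\sqrt n$ for large $M$. ∎

*Proof of Corollary 2.2.* Take $f$ from Theorem 2.1, with depth $D-2$ if $D\ge5$ and with depth three otherwise. Put
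$$
\varepsilon=n^{-1/3},\qquad p=\mathrm Ef,\qquad p'=\mathrm P\big(f(x)=f(x^\varepsilon)=1\big).
$$
As $n\to\infty$, we have $p\to1/2$ and $p'\to1/4$.

Let $k=\lceil\log n\rceil$ and $\ell=\lceil p^{-k}\rceil$, so that $\ell\le n$ for large $n$. Let $g$ be the OR of $\ell$ ANDs, each of $k$ copies of $f$, all on disjoint variables. Then $\mathrm P(g=0)=(1-p^k)^\ell\to1/e$, and so $\mathrm{Var}(g)\ge1/5$ for large $n$. Moreover,
$$
\begin{aligned}
\mathrm{Cov}\big(g(x),g(x^\varepsilon)\big)&=\big(1-2p^k+(p')^k\big)^\ell-(1-p^k)^{2\ell}\\
&\le\ell(p')^k\le2(p'/p)^k\le2(2/3)^k\le2n^{-2/5}.
\end{aligned}
$$
Since $(1-2\varepsilon)^{|S|}\ge e^{-4}$ for $|S|\le1/\varepsilon$, identity (5) gives, for large $n$,
$$
\sum_{1\le|S|\le n^{1/3}}\hat g(S)^2\le2e^4n^{-2/5}\le n^{-1/3}. \tag{19}
$$

If $D\ge5$, we compute $g$ by adding two layers, which multiplies the size by at most $n^2$. If $D\in\{3,4\}$, we distribute each AND over the top OR gates of its $k$ inputs and merge adjacent gates of the same type. The depth remains three, and the logarithm of the size grows by a factor $O(\log n)$.

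In both cases, after enlarging $C$, the size is at most $\exp((\log n)^{1+C/D})$. Take $n=\lfloor\exp((\log M)^{D/(D+C)})\rfloor$. Then the size is at most $M$ and $T\le n^{1/3}$, so (19) gives the asserted bound. Splitting the sum that defines $J(g)$ at $|S|=T$ gives $J(g)\le2/T$. ∎
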